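\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\rd}{{\rm d}}
\newcommand{\om}{\omega}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{A mobility edge for a random magnetic Laplacian on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

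\maketitle

\begin{abstract}
We construct stationary, mixing random magnetic fields on $\Z^2$ for which the
magnetic Laplacian has purely absolutely continuous spectrum between two
prescribed energies and pure point spectrum outside. The fields can have zero mean,
and they agree with a given i.i.d.\ field off a set of arbitrarily small density.
Extended states of this kind survive the addition of an Anderson potential.
The proof uses a form of spectral averaging for random fluxes that holds at all
energies.
\end{abstract}

\medskip

{\it Running title:} Mobility edge for a magnetic Laplacian

\section{Introduction}

This paper is about the discrete Laplacian on $\Z^2$ in a stationary random magnetic
field. The disorder enters only through the fluxes of the plaquets. For independent,
symmetrically distributed fluxes this is the random flux model, and physicists have long
debated whether it has extended states. The prevailing prediction is localization
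everywhere except at the band center \cite{AMW,LC,F}, although a mobility edge has
also been proposed \cite{ZA}.

Our main result is that a two dimensional random magnetic field with zero mean can
produce a sharp mobility edge. We start from i.i.d.\ fluxes with an arbitrary density
and change them on a random set of arbitrarily small density. The new field is
stationary and polynomially mixing. Its Hamiltonian has purely absolutely continuous
spectrum in an interval $[E_*,8-E_*]$ and pure point spectrum in the rest of the band
$[0,8]$. A different change on the same set gives pure point spectrum throughout the band.

We do not decide the question for exactly independent fluxes, since our field has
long range correlations and they are essential. The result shows that the answer
cannot follow from mixing, local randomness and the absence of a mean field alone.
One of our theorems does apply to the i.i.d.\ model, at all energies. It is the magnetic
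counterpart of the Simon--Wolff criterion \cite{SW} and of the theorems of
Jak\v{s}i\'c and Last \cite{JL1,JL2} on purity of the absolutely continuous spectrum and
simplicity of the singular spectrum.

Earlier localization results for random magnetic fields concern spectral edges. Klopp,
Nakamura, Nakano and Nomura \cite{KNNN} treated fluxes that cancel in pairs.
Erd\H{o}s and Hasler \cite{EH} allowed independent fluxes bounded away from $0$ and $\pi$.
They proved a Wegner estimate below the energy $4-\sqrt8$ and deduced localization near
the edges. For the continuum see \cite{EH2,EH3}. Without a magnetic field, recent
preprints of OpenAI prove pure point spectrum for the planar Anderson model with
uniform potentials at every disorder \cite{O1}, and absolutely continuous spectrum at
weak disorder in dimension $d\ge3$ \cite{O2}, where the mobility edge is not located.
The basic inequality of \cite{O1} uses time reversal symmetry. Theorem~\ref{thm:pot}
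below shows that the conclusion of \cite{O1} can fail in a mixing magnetic background,
even one whose law is invariant under time reversal.

Mobility edges have been established on trees \cite{AL} and for quasiperiodic operators
\cite{W}. In the plane, random Landau Hamiltonians have a dynamical transition
\cite{GKS}, but the spectral type at the transition is unknown. Extended states occur for
random fields that are constant in one direction \cite{LWW}, and when a wave can vanish
on all disordered sites \cite{ES}. They also occur along a single boundary or
interface of a Hall insulator, straight \cite{FGW,BW,BY} or curved \cite{DZ}, but such
systems are not stationary in the plane. We know of no earlier $\Z^2$-ergodic
Schr\"odinger operator that has absolutely continuous spectrum in the presence of
independent noise on every plaquet or site.

The proof has two parts. First we build two interlocking trees of thick walls, with
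fluxes close to $\alpha$ and $-\alpha$. A geometry of this kind was used in percolation
theory by H\"aggstr\"om and Mester \cite{HM}. At an energy in a gap of the Hofstadter
operator, a net current flows between the two trees whatever the field between them
may be. It is a version of the snake states of \cite{ZA,LC}, and we compute it from the
magnetization, following an idea of St\v{r}eda \cite{St}, see also \cite{CMT}. For irrational
$\alpha/2\pi$, almost every energy between the extremes of the Hofstadter spectrum lies
in a gap. Beyond these extremes the walls form closed barriers.

The second part passes from almost every energy to the whole spectral measure. Here we
develop the observation of \cite{EH} that a flux different from $0$ and $\pi$ forces a
current, which can replace monotonicity. In \cite{EH} the energy restriction is needed
to find a plaquet on which an eigenfunction is not small. We only need a cycle on which it does not
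vanish, and we obtain one throughout the band by counting transcendence degrees.

\section{Model and Statements of Results}

Our conventions are those of \cite{EH}. Let $\T=\R/2\pi\Z$. A vector potential assigns
a value $A(x,y)=-A(y,x)\in\T$ to each ordered pair of neighbors in $\Z^2$. The
Hamiltonian $H=H(A)$ acts on $\ell^2(\Z^2)$ by
$$
(H\psi)(x)=\sum_{y\sim x}\big(\psi(x)-e^{iA(x,y)}\psi(y)\big).
$$
The flux $\om_x$ is the counterclockwise sum of $A$ around the plaquet with lower left
corner $x$. The magnetic field $\om=\rd A$ is thus a function on $\Z^2$, and it
determines $H$ up to a gauge transformation. We write $|x|$ for the maximum norm,
$\Lambda_r(x)=\{y:|y-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$. The inner product
$(\varphi,\psi)$ is antilinear in $\varphi$, and we also use it when one function has
finite support and the other is arbitrary. The Green function is
$G(x,y;z)=(\delta_x,(H-z)^{-1}\delta_y)$.

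The Hofstadter operator $H_\beta$ is the Hamiltonian with constant flux $\beta$. It
satisfies $\sigma(H_\beta)=\sigma(H_{-\beta})=8-\sigma(H_\beta)$, and
$$
\sigma(H_0)=[0,8],\qquad \min\sigma(H_\pi)=E_{\rm crit}:=4-\sqrt8 .
$$

We call a stationary random function on $\Z^2$ {\it polynomially mixing} if for each finite
$U\subset\Z^2$ there is a constant $C_U$ such that
$$
|\PP({\cal A}\cap{\cal B})-\PP({\cal A})\PP({\cal B})|\le C_U|z|^{-1/8}
$$
for all events $\cal A$ and $\cal B$ determined by its values in $U$ and $U+z$,
respectively. The following condition expresses that the field is locally random.
It holds for i.i.d.\ fluxes with a density.

\bigskip
\noindent
{\bf Assumption R.} The field $\om$ is stationary. For every finite $U\subset\Z^2$, the
conditional law of $(\om_x)_{x\in U}$ given the other fluxes is absolutely continuous.

\begin{theorem}\label{thm:edge}
Let $\om^0$ be an i.i.d.\ field with single flux density $\rho$, and let $\varepsilon>0$.
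For all but countably many $E_*\in(0,E_{\rm crit})$ there is a field $\om$, satisfying
Assumption~{\bf R}, such that the pair $(\om^0,\om)$ is stationary and polynomially mixing,
$\PP(\om_x\ne\om^0_x)<\varepsilon$, and the following statements hold almost surely.
\begin{itemize}
\item[(a)] The interval $[E_*,8-E_*]$ is contained in $\sigma(H)$, and the spectrum in it
is purely absolutely continuous.
\item[(b)] Outside this interval the spectrum is pure point and simple, and each
eigenfunction satisfies $|\psi(x)|\le C_\psi\exp(-|x|^{1/9})$.
\item[(c)] If $0\in\supp\rho$, then $\sigma(H)=[0,8]$.
\end{itemize}
If $\rho$ is even, then $\om$ and $-\om$ have the same law.

There is also a field $\om'$, with the same regularity, mixing and closeness to $\om^0$,
for which the conclusion of (b) holds at all energies.
\end{theorem}

\noindent
{\bf Remark.} The uniform density is allowed. The exponents $1/8$ and $1/9$ come from a
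convenient choice of scales, and we have not optimized them.

\bigskip

The existence of extended states does not depend on any special property of the disorder.

\begin{theorem}\label{thm:pot}
For every $\varepsilon>0$ there is a stationary, polynomially mixing field $\om$ with values
in $\{0,\pm\pi/2\}$, with the same law as $-\om$ and with $\PP(\om_x\neq0)<\varepsilon$,
such that almost surely
$$
[2.14,\,2.16]\subset\sigma_{\rm ac}(H+V)\qquad\text{for every }\
V:\Z^2\to[-\tfrac34,\tfrac34].
$$
\end{theorem}

In particular $V$ may be i.i.d.\ and uniform in $[-h,h]$ with $0<h\le3/4$. For such $V$ the
operator $H_0+V$ has pure point spectrum according to \cite{O1}.

Our last theorem reduces the spectral type to a question about the Green function at
a fixed energy. It places no restriction on the energy or on the support of the fluxes.

\begin{theorem}\label{thm:crit}
Suppose that Assumption {\bf R} holds, and let $I\subset\R$ be a Borel set.
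\begin{itemize}
\item[(a)] Almost surely the singular spectrum of $H$ is simple.
\item[(b)] Suppose that for almost every $\om$ and Lebesgue almost every $E\in I$ there is
an $x$ with $\im G(x,x;E+i0)>0$. Then almost surely the spectrum in $I$ is purely absolutely
continuous.
\item[(c)] Let $m:\Z^2\to[1,\infty)$. Suppose that for almost every $\om$ and Lebesgue
almost every $E\in I$ we have $\sum_y m(y)|G(y,x;E+i0)|^2<\infty$ for all $x$. Then almost
surely the spectrum in $I$ is pure point, and its eigenfunctions satisfy
$\sum_y m(y)|\psi(y)|^2<\infty$.
\end{itemize}
\end{theorem}

\section{Proof of the mobility edge: Theorems \ref{thm:edge} and \ref{thm:pot}}

Let $V$ be a bounded real potential, possibly zero. For the operator $H+V$ put
$$
\mu_{xy}(B)=(\delta_x,1_B(H+V)\delta_y),\qquad \mu=\sum_x2^{-|x|}\mu_{xx},\qquad
\Phi_E(x,y)=\frac{\rd\mu_{xy}}{\rd\mu}(E).
$$
For $\mu$-almost every $E$, the kernel $\Phi_E$ is positive semidefinite and nonzero,
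and its columns solve $(H+V-E)\psi=0$.

Fix a multiple $\ell_0\ge16$ of four, and define scales by
$$
\ell_{k+1}=\ell_k^2,\qquad w_k=\ell_{k-1},\qquad\text{so that }\ \ell_{k+2}=w_k^8 .
$$
A {\it labelling} declares each $x\in\Z^2$ to be either {\it free} or a {\it wall point}.
It gives each wall point a level $k_x\ge1$ and a number $\tau_x\in[-1,1]$. The next two
propositions are proved in Sections~\ref{sec:walls} and~\ref{sec:current}. We write
$\partial D$ for the set of endpoints of the edges that leave $D$.

\begin{proposition}\label{prop:walls}
There is a stationary, polynomially mixing random labelling, invariant in law under
$\tau\to-\tau$, in which the origin is a wall point with probability at most $2/\ell_0$.
Almost surely there are arbitrarily large squares of free points, and for all large $k$
there are rectangles $D_k$ and points $p_k^\pm$ with the following properties.
\begin{itemize}
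\item[(W1)] We have $\Lambda_{w_k}\subset D_k\subset\Lambda_{\ell_{k+1}}$. All points within
distance $w_k/4$ of $\partial D_k$ are wall points of level at least $k$. Between
neighboring points of this set, $\tau$ changes by at most $2/w_k$.
\item[(W2)] A lattice path of length at most $2\ell_{k+2}$ joins $p_k^\pm$ to $p_{k+1}^\pm$.
All points within distance $w_k/4$ of this path are wall points of level at least $k$
with $\tau=\pm1$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:current}
Let $\alpha\in\T$ and $h\ge0$. Let $\Delta$ be a compact interval in the convex hull of
$\sigma(H_\alpha)$ with $\dist(\Delta,\sigma(H_\alpha))>h$. Then there is a $\delta>0$ for
which the following holds. Take a labelling with property (W2), a field $\om$ and a bounded
potential $V$. Suppose that
$$
|\om_x\mp\alpha|\le\delta,\qquad |V(x)|\le h
$$
at all wall points $x$ of sufficiently high level with $\tau_x=\pm1$. Then Lebesgue measure
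on $\Delta$ is absolutely continuous with respect to $\mu$.
\end{proposition}

We also need to know that a slowly varying field is opaque at energies outside the local
Hofstadter spectrum.

\begin{lemma}\label{lem:barrier}
For $g>0$ and $h\ge0$ there are an integer $r\ge1$ and a $\delta>0$ with the following
property. Let $X\subset[0,8]$ be a Borel set, and let $|V|\le h$ on $\Lambda_R(x)$. Suppose
that for each box $\Lambda_r(y)\subset\Lambda_R(x)$ there is a $\beta$ such that
$|\om-\beta|\le\delta$ on this box and $\dist(X,\sigma(H_\beta))\ge h+g$. If $E\in X$ and
$(H+V-E)\psi=0$ on $\Lambda_R(x)$, then
\be\label{decay}
|\psi(x)|\le2^{-\lfloor R/r\rfloor}\max_{\Lambda_R(x)}|\psi| .
\ee
Moreover,
\be\label{mass}
\mu_{xx}(X)\le4^{-\lfloor R/r\rfloor}(2R+1)^2 .
\ee
\end{lemma}

\noindent
{\bf Proof.} Let $B=\Lambda_r(y)\subset\Lambda_R(x)$ and $M=\max_B|\psi|$. Choose the gauge of
$H_\beta$ so that its vector potential differs from $A$ by at most $2r\delta$ on the edges
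of $B$. The spectrum of $H'=H_\beta+1_BV$ has distance at least $g$ from $E$. By the
Combes--Thomas estimate, $|(H'-E)^{-1}(y,u)|\le Ce^{-c|y-u|}$, with constants depending only
on $g$. The function $(H'-E)1_B\psi$ is bounded by $8r\delta M$ on $\Lambda_{r-1}(y)$ and by
$(16+h)M$ elsewhere. Hence
$$
|\psi(y)|\le C(r\delta+re^{-cr})M\le M/2
$$
if we first choose $r$ large and then $\delta$ small. Iteration gives \eqref{decay}.

Now apply \eqref{decay} to $\psi=\Phi_E(\cdot,x)$. Since
$|\Phi_E(y,x)|^2\le\Phi_E(x,x)\Phi_E(y,y)$, we obtain
$\Phi_E(x,x)\le4^{-\lfloor R/r\rfloor}\sum_{y\in\Lambda_R(x)}\Phi_E(y,y)$. Integration over
$X$ proves \eqref{mass}.
\qed

For constant fields, letting $R\to\infty$ in \eqref{mass} recovers the well known
continuity of $\sigma(H_\beta)$ in $\beta$ for the Hausdorff distance.

\bigskip
\noindent
{\bf Proof of Theorem \ref{thm:edge}.} The function $E_0(\beta)=\min\sigma(H_\beta)$ is
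continuous, with $E_0(0)=0$ and $E_0(\pi)=E_{\rm crit}$. We exclude the countably many values
$E_*=E_0(\beta)$ with $\beta\in2\pi\Q$. Let $\alpha$ be the largest $\beta\in[0,\pi]$ with
$E_0(\beta)=E_*$. Then $[E_*,8-E_*]$ is the convex hull of $\sigma(H_\alpha)$, and
\be\label{arc}
\sigma(H_\beta)\subset[E_*,8-E_*]\qquad\text{for all }\beta\in[\alpha,2\pi-\alpha].
\ee
The number $\alpha/2\pi$ is irrational. By the theorem of Last \cite{La} and Avila and
Krikorian \cite{AK}, the critical almost Mathieu operator has spectrum of measure zero
for every irrational frequency. Thus $\sigma(H_\alpha)$ has Lebesgue measure zero.

Take the labelling of Proposition~\ref{prop:walls} with $2/\ell_0<\varepsilon$. Let $u_x$ be
i.i.d.\ and uniform in $[-1,1]$, with $u$, $\om^0$ and the labelling independent. Put
$\om_x=\om_x^0$ at free points and
\be\label{field}
\om_x=\pi-(\pi-\alpha)\tau_x+\frac{u_x}{k_x}
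\ee
at wall points. Without the last term, \eqref{field} lies in $[\alpha,2\pi-\alpha]$, equals
$\pm\alpha$ in $\T$ when $\tau_x=\pm1$, and changes sign in $\T$ with $\tau_x$. Given the
labelling, the pairs $(\om^0_x,\om_x)$ are independent, their laws depend only on the label
at $x$, and each $\om_x$ has a density. This gives Assumption~{\bf R}, the mixing property,
the closeness to $\om^0$ and the symmetry.

(a) Up to a null set, $[E_*,8-E_*]$ is a countable union of compact intervals disjoint from
$\sigma(H_\alpha)$. Proposition~\ref{prop:current} applies to each of them with $h=0$,
because the last term in \eqref{field} tends to zero with the level. So for almost every
$E\in[E_*,8-E_*]$ some $\mu_{xx}$ has positive density at $E$, that is,
$\im G(x,x;E+i0)>0$. Theorem~\ref{thm:crit}(b) gives the claim.

(b) The Stieltjes transform of a complex measure of total variation at most one satisfies
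the weak $L^1$ bound $|\{E:|G(y,x;E+i0)|>t\}|\le C/t$. By the Borel--Cantelli lemma, for
almost every $E$ all boundary values exist and
\be\label{poly}
|G(y,x)|\le C(1+|x|)^3(1+|y|)^3\qquad\text{for all }x,y .
\ee
Here we omit the argument $E+i0$. Fix $x$ and such an $E\in[0,8]\setminus[E_*,8-E_*]$.
Constants may depend on $x$, $E$ and $\om$.

For large $k$, the function $G(\cdot,x)$ solves the eigenvalue equation within distance
$w_k/4$ of $\partial D_k$. By (W1), \eqref{arc} and \eqref{field}, Lemma~\ref{lem:barrier}
applies around each $b\in\partial D_k$ with $R=w_k/4$ and $X=\{E\}$. Together with
\eqref{poly} it gives $|G(b,x)|\le C\ell_{k+1}^3e^{-cw_k}$. For $y\notin D_k$ the resolvent
identity reads
$$
G(y,x)=-\sum_{a,b\in\partial D_k}G(y,a)\,[H,1_{D_k}](a,b)\,G(b,x).
$$
Therefore $|G(y,x)|\le C(1+|y|)^3\ell_{k+1}^7e^{-cw_k}$. For a distant $y$, choose the largest
$k$ with $y\notin D_k$. Then $|y|\le\ell_{k+2}=w_k^8$, so
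$$
|G(y,x)|\le C\exp(-c|y|^{1/8}).
$$
Parts (a) and (c) of Theorem~\ref{thm:crit}, with $m(y)=\exp(2|y|^{1/9})$, prove (b).

(c) For each $L$ there are infinitely many disjoint free squares of side $L$. Almost surely
all fluxes in one of them are within $L^{-2}$ of zero. Weyl's criterion then gives
$\sigma(H)\supset\sigma(H_0)=[0,8]$.

Finally, define $\om'$ by using $\alpha+u_x/k_x$ in place of \eqref{field}. The proof of (b)
now applies to almost every $E\in[0,8]\setminus\sigma(H_\alpha)$, hence to almost every
$E\in[0,8]$.
\qed

\noindent
{\bf Proof of Theorem \ref{thm:pot}.} Put $\om_x=\frac\pi2\sgn\tau_x$ at wall points and
$\om_x=0$ at free points. The Floquet determinant of $H_{\pi/2}-E$ is
$$
(E-4)^4-8(E-4)^2+4-2\cos\theta_1-2\cos\theta_2 .
$$
Hence $H_{\pi/2}$ has a gap with endpoints $4-(4+\sqrt8)^{1/2}=1.386\ldots$ and
$4-(4-\sqrt8)^{1/2}=2.917\ldots$. Apply Proposition~\ref{prop:current} with $\alpha=\pi/2$,
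$h=3/4$ and $\Delta=[2.14,2.16]$.
\qed

\noindent
{\bf Remark.} Extended states also occur under the hypotheses of the Wegner estimate in
\cite{EH}, which allow independent fluxes with different laws. Take $\alpha$ as in the proof
of Theorem~\ref{thm:edge}, and take $\Delta$ in a gap of $H_\alpha$ below $E_{\rm crit}$. Let
$\rho$ be smooth, even and supported very close to $\pm\alpha$. Change only signs, by putting
$\om_x=\tau_x|\om_x^0|$ where $\tau_x=\pm1$. Given the labelling, this field satisfies those
hypotheses. Its spectrum in $\Delta$ is purely absolutely continuous, by
Proposition~\ref{prop:current} and Theorem~\ref{thm:crit}(b).

\section{Proof of Proposition \ref{prop:walls}}\label{sec:walls}

By the $k$-axis we mean the first coordinate axis for odd $k$ and the second for even $k$.
On this axis consider the {\it bars} $j\ell_k+\{1,\dots,w_k\}$, $j\in\Z$, and give the $j$-th
bar the sign $(-1)^j$. A {\it $k$-pattern} is a translate of this configuration, chosen
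uniformly modulo its period $2\ell_k$.

We first define a law $\PP_n$ with $n$ levels. The plane is the only {\it cell} of level
$n+1$. For $k=n,n-1,\dots,1$, draw an independent $k$-pattern for each cell $Q$ of level
$k+1$. Each bar contained in the projection of $Q$ on the $k$-axis determines a {\it wall}
of level $k$. It consists of the points of $Q$ that project into the bar, and it has the sign
of the bar. The parts of $Q$ between consecutive walls are the cells of level $k$. The two
end parts of $Q$, and all cells of level one, are left free.

For $k<n$, a cell of level $k$ is a rectangle with side $\ell_k-w_k$ along the $k$-axis and
side $\ell_{k+1}-w_{k+1}$ along the other axis. It is enclosed by two walls of level $k$
with opposite signs and two walls of level $k+1$ with opposite signs. Each of the first two
runs from one of the last two to the other. So a wall of level $k<n$ and sign $s$ has one
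end on a wall of level $k+1$ and sign $-s$. At its points of distance $t\ge1$ from that wall
we put
$$
\tau=s\min\{1,\,2t/w_k-1\}.
$$
We call the part $t\le w_k$ the {\it gate} of the wall. On walls of level $n$ we put $\tau=s$.

The law $\PP_n$ is stationary. Shifting every $k$-pattern by $\ell_k$ changes $\tau$ into
$-\tau$. The origin lies in a wall of level $k$ with probability at most $w_k/\ell_k=1/w_k$,
and $\sum_k1/w_k\le2/\ell_0$.

\medskip

Next we let $n\to\infty$. Call a finite set $U$ {\it $k$-central} if, for each level $j$ with $k\le j\le n$,
it lies in a cell of level $j$, at distance more than $2w_j$ from the two walls of level $j$
that bound this cell. Suppose that $U$ is $(j+1)$-central. Along the $j$-axis it is then more
than $2w_{j+2}=2\ell_{j+1}$ from the ends of its cell of level $j+1$, so the bars of the
$j$-pattern next to $U$ do produce walls. Thus $U$ is $j$-central unless its projection is
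within $2w_j$ of a bar. This has conditional probability at most $C_U/w_j$. Consequently
\be\label{central}
\PP_n(U\text{ is not $k$-central})\le C_U/w_k .
\ee

Let $2\le k\le n$. Condition on all patterns of level at least $k$, and suppose that $U$ is
$k$-central. The gates of level $k-1$ do not meet $U$. The walls and cells of levels $k-1$ and
$k-2$ that meet $U$ are formed as if the cell of level $k$ were the whole plane, since the
relevant ends are too far away to affect them. Hence the conditional law of the labels in $U$
is their law under $\PP_{k-1}$. By \eqref{central}, the laws of these labels under $\PP_n$
converge in total variation. The limits define a stationary law $\PP$, with the same
symmetry and density bound.

Suppose that $\ell_{k+1}\le|z|<\ell_{k+2}$ and $n>k$. If $U$ and $U+z$ are both $k$-central,
they lie in different cells of level $k$. Their labels are then conditionally independent, with
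the laws just described. So the joint law is within
$C_U/w_k\le C_U|z|^{-1/8}$ of the product of its marginals in total variation. This proves
polynomial mixing, and in particular ergodicity.

The walls and cells of a given level around the origin can be recognized from the labels in a
bounded window. Bounds on their probabilities therefore pass from $\PP_n$ to $\PP$. Given a cell
of level $k+1$, its first $\ell_k/2$ layers along the $k$-axis meet no bar with probability at
least $1/3$, and they are then free. By ergodicity, arbitrarily large free squares exist almost
surely. By \eqref{central}, the origin is almost surely $k$-central, now with $n=\infty$, for all large $k$.

\medskip

For such $k$ let $Q_k$ be the cell of level $k$ containing the origin. Let $W_k^\pm$ be the two
walls of level $k$ that bound it, and let $p_k^\pm$ be a lattice point closest to the center of
$W_k^\pm$. Along the $k$-axis, the walls $W_k^\pm$ lie within $\ell_k$ of the origin, while the
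gates of $W_{k+1}^\pm$ are at distance at least $2\ell_{k+1}-\ell_k$ from it.

Let $D_k$ be $Q_k$ enlarged by $w_k/2$ on each side. The $w_k/4$-neighborhood of
$\partial D_k$ lies in the four walls $W_k^\pm$, $W_{k+1}^\pm$ and avoids the gates of the last
two. The definition of $\tau$ gives (W1).

For (W2), start at $p_k^\pm$ and follow the center line of $W_k^\pm$ away from its gate. It
enters $W_{k+1}^\pm$, which has the same sign. Continue to the center line of that wall, and
follow it to $p^\pm_{k+1}$. This path has length at most $\ell_{k+1}+\ell_{k+2}$. Its
$w_k/4$-neighborhood lies in the two walls and avoids both gates.
\qed

\section{Proof of Proposition \ref{prop:current}}\label{sec:current}

Fix an orientation for each edge. For an edge $e=(x,y)$, the current operator
$J_e=\partial H/\partial A(e)$ is given by
\be\label{J}
(\varphi,J_e\psi)=-ie^{iA(x,y)}\overline{\varphi(x)}\psi(y)
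+ie^{-iA(x,y)}\overline{\varphi(y)}\psi(x).
\ee
The signed measure $\nu_e(B)=\Tr J_e1_B(H+V)$ satisfies
\be\label{nu}
|\nu_e|\le\mu_{xx}+\mu_{yy}.
\ee
The diagonal entries of a function of $H+V$ are gauge invariant. For $F\in C^\infty(\R)$ we
define the magnetization at the plaquet $p$ by
$$
M_F(p;\om,V)=\sum_{x}\frac{\partial}{\partial\om_p}\,F(H+V)(x,x).
$$

\begin{lemma}\label{lem:mag}
Fix $V_0\ge0$ and consider potentials with $|V|\le V_0$. The series converges absolutely.
The function $M_F$ is translation covariant, and it is uniformly continuous in $(\om,V)$ for
the product topology. If $p$ and $q$ are the plaquets to the left and right of an edge $e$, then
\be\label{curl}
M_F(p;\om,V)-M_F(q;\om,V)=\int F'\,\rd\nu_e .
\ee
For a constant field,
\be\label{streda}
M_F(p;\beta,0)=\frac{\rd}{\rd\beta}F(H_\beta)(0,0).
\ee
\end{lemma}

\noindent
{\bf Proof.} First let $F$ be a polynomial of degree $n$, bounded by one on $[-V_0,8+V_0]$. Then
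$F(H+V)(x,x)$ is a sum over closed walks of length at most $n$. It depends only on $(\om,V)$ in
$\Lambda_n(x)$, and it is a trigonometric polynomial of degree at most $n$ in each flux. By
Bernstein's inequality each term of $M_F$ is bounded by $n$. At most $(2n+1)^2$ terms are nonzero.

For a large box $\Lambda$, the number $M_F(p)$ is the $\om_p$-derivative of
$\Tr F(1_\Lambda(H+V)1_\Lambda)$, with the trace taken in $\ell^2(\Lambda)$. On gauge invariant
functions we have $\partial/\partial A(e)=\partial/\partial\om_p-\partial/\partial\om_q$.
Cyclicity of the trace gives \eqref{curl}. In a constant field, translation invariance turns the
sum over $x$ into $\sum_q\partial F(H)(0,0)/\partial\om_q$. This is \eqref{streda}.

A smooth $F$ has an expansion in the Chebyshev polynomials of $[-V_0,8+V_0]$ whose
coefficients decay faster than any power of $n$. The preceding bounds allow termwise
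differentiation and give uniform convergence. All assertions follow.
\qed

\noindent
{\bf Proof of Proposition \ref{prop:current}.} We may assume that $\Delta$ has nonempty
interior. Take $r$ and $\delta$ from Lemma~\ref{lem:barrier} with
$g=\dist(\Delta,\sigma(H_\alpha))-h$. Let $f$ be smooth and supported in the interior of
$\Delta$, and put $F(\lambda)=-\int_\lambda^\infty f$.

We begin with constant fields. For $\beta$ near $\alpha$, the interval $\Delta$ lies in a gap
of $H_\beta$. Let $N(\beta)$ be the diagonal entry of the spectral projection below this gap.
Then $0<N<1$ and $F(H_\beta)(0,0)=-N(\beta)\int f$. By Lemma~\ref{lem:mag}, $N$ is continuously
differentiable. Since $F(H_\beta)(0,0)$ is even in $\beta$,
\be\label{bulk}
M_F(p;\pm\alpha,0)=\mp N'(\alpha)\int f .
\ee

We recall why $N'(\alpha)\ne0$. By Floquet theory, $qN(2\pi j/q)\in\Z$. For Farey neighbors
$j/q<j'/q'$, whose difference is $1/qq'$, the difference quotient of $t\mapsto N(2\pi t)$ is
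therefore an integer. Such pairs accumulate at every point. So the continuous function $2\pi N'$
is a constant integer near $\alpha$. If it were zero, the constant $N$ would belong to
$q^{-1}\Z\cap q'^{-1}\Z=\Z$, contrary to $0<N<1$.

Next suppose that $|\om\mp\alpha|\le\delta$ and $|V|\le h$ on the whole plane. Then
$\mu(\Delta)=0$ by \eqref{mass}, so $M_F(p;\om,V)$ is independent of $p$ by \eqref{curl}. If
$(\om,V)$ equals $(\pm\alpha,0)$ outside a finite set, we send $p$ to infinity and find that
$M_F$ has the value \eqref{bulk}.

Now let $(\om,V)$ be as in the proposition. Replace it by $(\pm\alpha,0)$ outside
$\Lambda_{w_k/4}(p_k^\pm)$. By uniform continuity this changes $M_F(p_k^\pm)$ by $o(1)$ as
$k\to\infty$. By (W2), the modified pair is of the kind just considered. Hence
\be\label{limit}
M_F(p_k^+;\om,V)-M_F(p_k^-;\om,V)\longrightarrow-2N'(\alpha)\int f .
\ee

Sum \eqref{curl} along a path of plaquets from $p_k^-$ to $p_k^+$. This writes the left side of
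\eqref{limit} as $\int f\,\rd\nu^{(k)}$, where $\nu^{(k)}$ is a finite sum of measures
$\pm\nu_e$. By \eqref{nu}, $\nu^{(k)}$ is absolutely continuous with respect to $\mu$. We
choose the path for $k+1$ by attaching the two paths in (W2) to the path for $k$. For large $k$, the bound
\eqref{mass} applies with $R=w_k/4-1$ at the endpoints of each newly crossed edge. Thus
$$
|\nu^{(k+1)}-\nu^{(k)}|(\Delta)\le C\ell_{k+2}w_k^2e^{-cw_k}=Cw_k^{10}e^{-cw_k}.
$$
The right side is summable. On $\Delta$, the measures $\nu^{(k)}$ therefore converge in total
variation, and their limit is again absolutely continuous with respect to $\mu$. By
\eqref{limit}, in the interior of $\Delta$ this limit is the nonzero multiple $-2N'(\alpha)$ of
Lebesgue measure.
\qed

\section{Proof of the spectral criteria: Theorem \ref{thm:crit}}

Throughout this section $V=0$. The theorem is gauge invariant, so we may apply a gauge
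transformation with independent uniform phases. Given $\om$, the potential $A$ is then Haar
distributed among the potentials with $\rd A=\om$. We will use the following principle.

\begin{itemize}
\item[($*$)] Fix finitely many edges. Suppose that a Borel set of potentials has Lebesgue measure
zero in the variables $A(e)$ of these edges, for all values of the other variables. Then it has
probability zero.
\end{itemize}

Indeed, replace the fluxes of the plaquets adjacent to these edges by independent uniform
ones. By Assumption~{\bf R}, the original law of $A$ is absolutely continuous with respect to the
new law. The new law is invariant under shifts of the chosen variables, so Fubini's theorem
proves ($*$).

Call $A$ {\it generic} if the numbers $e^{iA(e)}$, one for each edge, are algebraically
independent over $\Q$. By ($*$), $A$ is almost surely generic.

A fixed number $E$ is almost surely not an eigenvalue. To see this, let $P$ be its
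eigenprojection. A solution in $\Lambda_L$ is determined by its values on the two outer layers, so
$\Tr1_{\Lambda_L}P\le CL$. Stationarity gives $\E P(0,0)\le C/L$ for all $L$. In particular, almost
surely $\mu$ gives no weight to the algebraic numbers.

The key to the proof is the following lemma, which is proved in Section~\ref{sec:cycle}. No growth
condition on $\psi$ is needed.

\begin{lemma}\label{lem:cycle}
Let $A$ be generic, let $E\in\R$ be transcendental, and let $e$ be an edge. Let $\widetilde H$ be a
matrix that agrees with $H$ outside the $2\times2$ block of $e$. If $\psi\neq0$ and
$(\widetilde H-E)\psi$ is nonzero at no more than one site, then $\supp\psi$ contains a cycle that
does not use $e$.
\end{lemma}

We combine it with a bilinear form of the observation from \cite{EH} mentioned in the
introduction. Let $\Z^2_e$ be the connected graph obtained by deleting the edge $e$.

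\begin{lemma}\label{lem:wronski}
Let $A$ be generic, and suppose that $(\varphi,J_a\psi)=0$ for all edges $a\ne e$. Let $\cal C$ be a
connected component of $\supp\psi$ in $\Z_e^2$. Then $\varphi$ vanishes at the sites outside
$\cal C$ that are adjacent to $\cal C$ in $\Z^2_e$. If $\cal C$ contains a cycle of $\Z^2_e$, then $\varphi$ also vanishes on
$\cal C$.
\end{lemma}

\noindent
{\bf Proof.} The first claim is immediate from \eqref{J}. On $\cal C$, the function
$\chi=\overline\varphi/\psi$ satisfies $\chi(y)=e^{2iA(x,y)}\chi(x)$ along each edge. For generic
$A$, the product of these factors around a cycle is not one. Hence $\chi=0$.
\qed

The hypothesis of this lemma is symmetric in $\varphi$ and $\psi$. Taking $\varphi=\psi$, we see
that a function $\psi$ as in Lemma~\ref{lem:cycle} has $(\psi,J_a\psi)\ne0$ for some $a\neq e$.

\medskip

For $e=(x,y)$ put $v_\theta=\delta_x-e^{-i\theta}\delta_y$. Then
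$$
H=K_e+v_\theta v_\theta^*\qquad\text{at }\theta=A(e),
$$
where $K_e$, the magnetic Laplacian of $\Z_e^2$, does not depend on $A(e)$. This is a rank one
perturbation, but the random variable moves the vector and not the coupling constant.

We call $E$ {\it regular} for an operator if all entries of its resolvent have finite boundary
values at $E+i0$. The other energies form a Lebesgue null set, which carries the singular
spectrum. When $E$ is regular for $K_e$, we denote the matrix of boundary values by $G_e$.

\begin{proposition}\label{prop:average}
For each edge $e$ let $N_e\subset\R$ be a Lebesgue null set that depends measurably on $K_e$.
Then almost surely $\mu(\bigcap_eN_e)=0$.
\end{proposition}

\noindent
{\bf Proof.} Fix $e$ and $K=K_e$, and write $H^\theta=K+v_\theta v_\theta^*$. The objects $J_e$,
$\mu$ and $\Phi_E$ below refer to $H^\theta$. We claim that for almost every $\theta$ and
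$\mu$-almost every $E\in N_e$,
\be\label{nocurrent}
(\psi,J_e\psi)=0\qquad\text{for every column $\psi$ of }\Phi_E .
\ee

Let $\xi_\theta$ be Krein's spectral shift function of the pair $H^\theta$, $K$. It has compact
support and values in $[0,1]$, and $\Tr(F(H^\theta)-F(K))=\int F'\xi_\theta$ for polynomials $F$
\cite[Chapter 11]{S}. The $\theta$-derivative of this trace is $\Tr J_eF'(H^\theta)$. This gives
the Birman--Solomyak formula \cite{BS},
$$
\int_{\theta_1}^{\theta_2}\Tr J_e1_B(H^\theta)\,\rd\theta=\int_B(\xi_{\theta_2}-\xi_{\theta_1})\,\rd E ,
$$
for all Borel sets $B$. Take for $B$ the intersections of $N_e$ with rational intervals. As
$\theta_1$ and $\theta_2$ are arbitrary, we find for almost every $\theta$ that
\be\label{trace}
\Tr J_e\Phi_E=0\qquad\text{for $\mu$-almost every }E\in N_e .
\ee

We must exclude cancellation between different solutions in \eqref{trace}. Let $R_\theta(z)$ and
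$R(z)$ be the $2\times2$ blocks at $e$ of the resolvents of $H^\theta$ and $K$. They satisfy
$R_\theta^{-1}=R^{-1}+v_\theta v_\theta^*$. For $\mu$-almost every $E\in N_e$, the Poisson integral
of $\mu$ at $E+i\eta$ diverges as $\eta\downarrow0$, and the ratio of the Poisson integrals of
$\mu_{xy}$ and $\mu$ tends to $\Phi_E(x,y)$. (This limit also provides a version of $\Phi_E$ that
is jointly measurable in $A$ and $E$.) If the block of $\Phi_E$ at $e$ has rank two, both eigenvalues
of $\im R_\theta(E+i\eta)$ diverge. Then $R_\theta^{-1}\to0$, and $E$ belongs to
$$
X_\theta=\Big\{E:\lim_{\eta\downarrow0}R(E+i\eta)^{-1}=-v_\theta v_\theta^*\Big\}.
$$

Suppose that rank two occurs on a subset of $N_e$ of positive $\mu$-measure. Then the range of
$1_{X_\theta}(H^\theta)$ is not contained in the cyclic subspace of $v_\theta$. The orthogonal
complement of this subspace reduces both $H^\theta$ and $K$, and they agree on it. So
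$1_{X_\theta}(K)\ne0$. The sets $X_\theta$ are pairwise disjoint, so this can happen for only
countably many $\theta$.

For all other $\theta$, the block has the form $\zeta\zeta^*$ for $\mu$-almost every $E\in N_e$. By
positivity, the restriction to $e$ of each column of $\Phi_E$ is a multiple of $\zeta$. Since
\eqref{trace} says that $(\zeta,J_e\zeta)=0$, the claim \eqref{nocurrent} follows.

By ($*$), almost surely \eqref{nocurrent} holds for all $e$ at $\mu$-almost every
$E\in\bigcap_eN_e$. We may assume that $A$ is generic and $E$ is transcendental. Then
Lemmas~\ref{lem:cycle} and~\ref{lem:wronski} force $\Phi_E=0$, which happens only on a $\mu$-null set.
\qed

The next proposition excludes singular states inside the continuum.

\begin{proposition}\label{prop:embedded}
Fix an edge $e$. For almost every pair $(A,E)$ such that $E$ is regular for $K_e$ and
$G_e\ne G_e^*$, we have $(v_\theta,G_ev_\theta)\ne-1$ for all $\theta\in\T$.
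\end{proposition}

\noindent
{\bf Proof.} In this proof write $K=K_e$, $G=G_e$ and $\Gamma=(G-G^*)/2i$. The kernel $\Gamma$ is
positive semidefinite. We may assume that $A$ is generic and $E$ is transcendental.

Let $W$ be Hermitian with finitely many nonzero entries, and suppose that $E$ is also regular for
$K+W$. The corresponding matrices are related by
\be\label{transfer}
\widetilde G=TG,\qquad\widetilde\Gamma=T\Gamma T^*,\qquad T=1-\widetilde GW .
\ee
At $E+i\eta$ this follows from the resolvent identity and $\Gamma=\eta GG^*$. Each entry of
\eqref{transfer} is a finite sum, so we can let $\eta\downarrow0$.

We use this for the perturbation $W_t$ that adds $t$ to $A(a)$, where $a\ne e$. For small $t$ the
energy $E$ stays regular, the entries of $G_t$ are smooth in $t$, and $\dot G=-GJ_aG$ at $t=0$. Let
$u_t$ be a smooth family of vectors supported in a fixed finite set. Suppose that
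$(u_t,\Gamma_tu_t)=0$ at $t=0$ and along a nonzero sequence $t\to0$. For these $t$, the vector
$T_t^*u_t=u_t-W_tG_t^*u_t$ is orthogonal to all columns of $\Gamma$. Since $G^*u_0=Gu_0$,
differentiation gives
\be\label{diff}
(Gu_0,J_a\varphi)=(\dot u_0,\varphi)\qquad\text{for every column $\varphi$ of }\Gamma .
\ee
The required sequences come from ($*$) and Lebesgue's density theorem. For almost every point
$(A,E)$ of any Borel set of pairs, and every edge $a$, there are arbitrarily small nonzero changes of
$A(a)$ that stay in the set.

\medskip
\noindent
\underline{Step 1:} For almost every pair with $\Gamma\neq0$, we have $\Gamma(z,z)>0$ for all $z$.

\medskip

Let $S=\{z:\Gamma(z,z)>0\}$, which is not empty. For $z\notin S$ put $g_z=G\delta_z=G^*\delta_z$. By
\eqref{diff} with $u_t=\delta_z$, we have $(g_z,J_a\varphi)=0$ for all $a\ne e$ and all columns
$\varphi$ of $\Gamma$.

Suppose that $S\ne\Z^2$, and choose $z\notin S$ adjacent in $\Z_e^2$ to some $z_1\in S$. The column
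$\Gamma(\cdot,z_1)$ is nonzero at $z_1$ and zero at $z$. Lemma~\ref{lem:wronski} shows that
$g_{z'}(z)=0$ for every $z'\notin S$. As $g_z(z')=\overline{g_{z'}(z)}$, the function $g_z$ is
supported in $S$.

On the other hand, $(K-E)g_z=\delta_z$. By Lemma~\ref{lem:cycle}, some component of $\supp g_z$
contains a cycle. All columns of $\Gamma$ vanish on this component by Lemma~\ref{lem:wronski}. This
contradicts $\supp g_z\subset S$.

\medskip
\noindent
\underline{Step 2:} The pairs with $\Gamma\ne0$ and $(v_\theta,Gv_\theta)=-1$ for some $\theta$ form a
null set.

\medskip

Consider a pair in this set to which Step 1 and the density argument apply. Put $v=v_\theta$ and
$v'=\partial_\theta v_\theta$. The imaginary part of the equation gives $\Gamma v=0$. With $e=(x,y)$,
this implies $\Gamma(x,y)=e^{i\theta}\Gamma(x,x)\ne0$. So $\theta=\arg\Gamma(x,y)$ is unique.

For $a\ne e$, let $\kappa_a\in\R$ be the derivative at $t=0$ of $\theta(t)=\arg\Gamma_t(x,y)$. The
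equation $(v_{\theta(t)},G_tv_{\theta(t)})=-1$ holds along a nonzero sequence $t\to0$. Put
$\psi=Gv=G^*v$. Differentiating this equation, and using \eqref{diff} with $u_t=v_{\theta(t)}$, we get
\be\label{two}
(\psi,J_a\psi)=\kappa_aj,\qquad(\psi,J_a\varphi)=\kappa_a(v',\varphi),\qquad
\text{where }j=2\re(v',\psi).
\ee
This holds for all $a\ne e$ and all columns $\varphi$ of $\Gamma$.

Since $(K-E)\psi=v$ and $(v,\psi)=-1$, the function $\psi$ is a nonzero solution of
$(K+vv^*-E)\psi=0$. By Lemma~\ref{lem:cycle}, its support has a component $\cal C$ containing a cycle.
Lemma~\ref{lem:wronski} and \eqref{two} show that $j\neq0$. For a column $\varphi$ of $\Gamma$, the function
$$
\widetilde\varphi=\varphi-j^{-1}(v',\varphi)\psi
$$
satisfies $(\psi,J_a\widetilde\varphi)=0$ for all $a\ne e$. It therefore vanishes on $\cal C$ and at all
adjacent sites. At an adjacent site outside $\cal C$ we have $\psi=0$, so all columns of $\Gamma$ would
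vanish there, contrary to Step 1. Hence ${\cal C}=\Z^2$, and every column $\varphi$ is a multiple of
$\psi$. But $(v,\varphi)=0$ and $(v,\psi)=-1$. So $\Gamma=0$, a contradiction.
\qed

\noindent
{\bf Proof of Theorem \ref{thm:crit}.} We will choose sets $N_e$ as in
Proposition~\ref{prop:average}, always including the energies that are not regular for $K_e$. Put
$v=v_{A(e)}$. On the orthogonal complement of the cyclic subspace of $v$ we have $H=K_e$, so the singular
spectrum there is carried by $N_e$. The singular spectral subspace of $H$ for $\R\setminus N_e$ is thus
contained in the cyclic subspace of $v$. Countably many such sets cover $\mu$-almost every energy by
Proposition~\ref{prop:average}. This proves (a).

The Stieltjes transforms of the spectral measures of $v$ for $K_e$ and $H$ are related by
$s\mapsto s/(1+s)$. Hence the singular part of the second measure is carried by the energies where the first
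transform tends to $-1$ \cite[Chapter 12]{S}. We conclude that almost surely, for almost every $E$ with
respect to the singular part of $\mu$, there is an edge $e$ with
\be\label{pole}
E\notin N_e\qquad\text{and}\qquad(v,G_ev)=-1 .
\ee

(b) By the hypothesis and \eqref{transfer}, $G_e\neq G_e^*$ for almost every $A$ and almost every $E\in I$.
Include in $N_e$ all $E\in I$ such that $(v_\theta,G_ev_\theta)=-1$ for some $\theta$. This set depends only
on $K_e$, and it is almost surely null by Proposition~\ref{prop:embedded}. Now \eqref{pole} is impossible in
$I$.

(c) Let $\cal D$ be the space of functions with $\sum_ym(y)|\psi(y)|^2<\infty$. If
$\psi=G(\cdot,x;E+i0)$ is in $\ell^2$, then $G(x,x;E+i0)=((H-E)\psi,\psi)$ is real. So there is no
absolutely continuous spectrum in $I$.

At energies regular for both $H$ and $K_e$, the resolvent identity expresses each column of $G_e$ as a
finite linear combination of columns of $G(\cdot,\cdot\,;E+i0)$. We may therefore include in $N_e$ all
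$E\in I$ for which some column of $G_e$ is not in $\cal D$. If $E\in I$ satisfies \eqref{pole}, then $G_ev$ is
an eigenfunction of $H$ and belongs to $\cal D$. Thus the singular part of $\mu$ in $I$ is carried by
eigenvalues. By (a), every eigenfunction with eigenvalue in $I$ is a multiple of such a function.
\qed

\section{Proof of the cycle lemma: Lemma \ref{lem:cycle}}\label{sec:cycle}

Let $S=\supp\psi$, and suppose that $S$ contains no cycle avoiding $e$. By symmetry we may assume that $e$
is horizontal.

If $S$ were finite, the site just above a highest point of $S$ would have exactly one neighbor in $S$,
joined to it by a vertical edge. So $(\widetilde H-E)\psi$ would be nonzero there. The same holds below a
lowest point, contrary to the hypothesis. Hence $s_r=|S\cap\Lambda_r|$ tends to infinity. We will show that
it must then grow exponentially.

Choose $r_0$ so that $\Lambda_{r_0}$ contains the endpoints of $e$ and the support of
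$(\widetilde H-E)\psi$. Outside this box, $(H-E)\psi=0$. For $r>r_0+2$ define
\begin{align*}
S_r&=S\cap(\Lambda_r\setminus\Lambda_{r_0}),\qquad B_r=(S\cap\Lambda_{r+1})\setminus S_r,\\
Z_r&=\{z\in\Lambda_r\setminus\Lambda_{r_0}: z\notin S,\ z\text{ has a neighbor in }S\}.
\end{align*}
Let ${\cal P}_1$ be the set of edges with both endpoints in $S\cap\Lambda_{r+1}$, and let ${\cal P}_2$ be the
set of edges between $Z_r$ and $S$. Let ${\mathbb K}_1$ be the field generated over $\Q$ by $E$, the values
of $\psi$ on $B_r$, and the phases $e^{iA(a)}$ with $a\in{\cal P}_1$.

The graph on $S_r$ is a forest. The restriction of $H$ to $S_r$ is therefore gauge equivalent to an integer
matrix, and the transcendental number $E$ is not one of its eigenvalues. Solving the eigenvalue equation on
$S_r$ by Cramer's rule, we find that all values of $\psi$ in $\Lambda_{r+1}$ belong to ${\mathbb K}_1$.

At a site $z\in Z_r$ the eigenvalue equation becomes
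$$
\sum_{y\sim z,\ y\in S}e^{iA(z,y)}\psi(y)=0 .
$$
It expresses one of these phases through the others, with coefficients in ${\mathbb K}_1$. Different sites $z$
involve disjoint sets of edges. So the field obtained from ${\mathbb K}_1$ by adjoining the phases of
${\cal P}_2$ is generated over $\Q$ by
$$
1+|B_r|+|{\cal P}_1|+|{\cal P}_2|-|Z_r|
$$
elements. Since $A$ is generic, its transcendence degree is at least $|{\cal P}_1|+|{\cal P}_2|$. It follows
that
\be\label{zeros}
|Z_r|\le1+|B_r|\le C+s_{r+1}-s_r ,
\ee
with $C$ independent of $r$.

Every point of $S$ in $\Lambda_{r-1}\setminus\Lambda_{r_0+1}$ is a corner of a plaquet contained in
$\Lambda_r\setminus\Lambda_{r_0}$. The corners of this plaquet cannot all belong to $S$, so one of them belongs
to $Z_r$. A point of $Z_r$ arises in this way from at most eight points of $S$. Together with \eqref{zeros} this
gives
$$
s_{r-1}\le C+8|Z_r|\le C'+8(s_{r+1}-s_{r-1}).
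$$
For all large $r$ we have $s_{r-1}\ge2C'$, and hence $s_{r+1}\ge\frac{17}{16}s_{r-1}$. This contradicts
$s_r\le(2r+1)^2$.
\qed

\begin{thebibliography}{99}

\bibitem{AL} Aggarwal, A., Lopatto, P.: Mobility edge for the Anderson model on the Bethe lattice.
arXiv:2503.08949.

\bibitem{AMW} Aronov, A.G., Mirlin, A.D., W\"olfle, P.: Localization of charged quantum particles in a
static random magnetic field. Phys. Rev. B {\bf 49} (1994).

\bibitem{AK} Avila, A., Krikorian, R.: Reducibility or nonuniform hyperbolicity for quasiperiodic
Schr\"odinger cocycles. Ann. of Math. {\bf 164} (2006).

\bibitem{BY} Becker, S., Yang, M.: Don't mind the gap: absolutely continuous edge spectrum in a mobility gap.
arXiv:2609.25000.

\bibitem{BS} Birman, M.Sh., Solomyak, M.Z.: Remarks on the spectral shift function. J. Soviet Math. {\bf 3}
(1975).

\bibitem{BW} Bols, A., Werner, A.H.: Absolutely continuous edge spectrum of Hall insulators on the lattice.
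Ann. Henri Poincar\'e {\bf 23} (2022).

\bibitem{CMT} Cornean, H.D., Moscolari, M., Teufel, S.: From orbital magnetism to bulk-edge correspondence.
Preprint (2021).

\bibitem{DZ} Drouot, A., Zhu, X.: Absolutely continuous spectrum for truncated topological insulators.
Preprint (2024).

\bibitem{ES} Elgart, A., Sodin, S.: The trimmed Anderson model at strong disorder: localisation and its
breakup. J. Spectr. Theory {\bf 7} (2017).

\bibitem{EH} Erd\H{o}s, L., Hasler, D.: Anderson localization for random magnetic Laplacian on $\Z^2$.
arXiv:1101.2139.

\bibitem{EH2} Erd\H{o}s, L., Hasler, D.: Wegner estimate and Anderson localization for random magnetic fields.
arXiv:1012.5185.

\bibitem{EH3} Erd\H{o}s, L., Hasler, D.: Anderson localization at band edges for random magnetic fields.
arXiv:1103.3744.

\bibitem{FGW} Fr\"ohlich, J., Graf, G.M., Walcher, J.: On the extended nature of edge states of quantum Hall
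Hamiltonians. Ann. Henri Poincar\'e {\bf 1} (2000).

\bibitem{F} Furusaki, A.: Anderson localization due to a random magnetic field in two dimensions.
Phys. Rev. Lett. {\bf 82} (1999).

\bibitem{GKS} Germinet, F., Klein, A., Schenker, J.: Dynamical delocalization in random Landau Hamiltonians.
Ann. of Math. {\bf 166} (2007).

\bibitem{HM} H\"aggstr\"om, O., Mester, P.: Some two-dimensional finite energy percolation processes.
Electron. Commun. Probab. {\bf 14} (2009).

\bibitem{JL1} Jak\v{s}i\'c, V., Last, Y.: Spectral structure of Anderson type Hamiltonians. Invent. Math.
{\bf 141} (2000).

\bibitem{JL2} Jak\v{s}i\'c, V., Last, Y.: Simplicity of singular spectrum in Anderson-type Hamiltonians.
Duke Math. J. {\bf 133} (2006).

\bibitem{KNNN} Klopp, F., Nakamura, S., Nakano, F., Nomura, Y.: Anderson localization for 2D discrete
Schr\"odinger operators with random magnetic fields. Ann. Henri Poincar\'e {\bf 4} (2003).

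\bibitem{La} Last, Y.: Zero measure spectrum for the almost Mathieu operator. Commun. Math. Phys. {\bf 164}
(1994).

\bibitem{LC} Lee, D.K.K., Chalker, J.T.: Unified model for two localization problems: electron states in
spin-degenerate Landau levels and in a random magnetic field. Phys. Rev. Lett. {\bf 72} (1994).

\bibitem{LWW} Leschke, H., Warzel, S., Weichlein, A.: Energetic and dynamic properties of a quantum particle in
a spatially random magnetic field with constant correlations along one direction. Ann. Henri Poincar\'e {\bf 7}
(2006).

\bibitem{O1} OpenAI: Pure-point spectrum for the two-dimensional Anderson model at every positive disorder.
Preprint (2026), github.com/openai/math.

\bibitem{O2} OpenAI: Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least
three. Preprint (2026), github.com/openai/math.

\bibitem{S} Simon, B.: {\it Trace Ideals and Their Applications}, 2nd ed. Amer. Math. Soc. (2005).

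\bibitem{SW} Simon, B., Wolff, T.: Singular continuous spectrum under rank one perturbations and localization
for random Hamiltonians. Comm. Pure Appl. Math. {\bf 39} (1986).

\bibitem{St} St\v{r}eda, P.: Theory of quantised Hall conductivity in two dimensions. J. Phys. C {\bf 15} (1982).

\bibitem{W} Wang, Y., Xia, X., You, J., Zheng, Z., Zhou, Q.: Exact mobility edges for 1D quasiperiodic models.
Commun. Math. Phys. {\bf 401} (2023).

\bibitem{ZA} Zhang, S.-C., Arovas, D.P.: Effective field theory of electron motion in the presence of random
magnetic flux. Phys. Rev. Lett. {\bf 72} (1994).

\end{thebibliography}

\end{document}
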